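\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,mathrsfs}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Mi}{\mathscr M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimB}{\overline{\dim}_{\mathrm B}}

\title{Geodesics between arbitrary points of Brownian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the geodesics between all pairs of points of an orientable Brownian surface of any genus, with or without boundary. The largest number of geodesics joining two points is $9$, $6$ or $4$, according to whether none, one or both of them lie on the boundary. The $27$ geodesic networks of the directed landscape all appear, and we compute the Hausdorff dimension of their sets of endpoints. In positive genus, a nonplanar network also appears with positive probability. Between interior points we exclude every other network but one, whose existence remains open.

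\medskip\noindent\textbf{Key words and phrases:} Brownian surfaces; Brownian map; geodesics; geodesic networks; Liouville quantum gravity.
\end{abstract}

\section{Introduction}

Bettinelli~\cite{Bet} described the geodesics issued from a uniformly chosen point of a Brownian surface, extending Le~Gall's theorem for the sphere~\cite{LG10}. At most three of them end at any interior point, and at most two at any boundary point. Our first aim is to remove the assumption that the starting point is typical. Our second aim is to find which graphs are drawn by the geodesics between two points.

Brownian surfaces are the scaling limits of uniform quadrangulations of a compact orientable surface. They were obtained along subsequences in~\cite{Bet}. The full convergence is due to Le~Gall~\cite{LG13} and Miermont~\cite{Mie} for the sphere, and to Bettinelli and Miermont~\cite{BM} in general.

Geodesics between exceptional points have so far been studied on the sphere. Angel, Kolesnik and Miermont~\cite{AKM} classified the networks whose endpoints are dense. Miller and Qian~\cite{MQ} proved that nearby geodesics overlap and that two points are joined by at most nine geodesics. They also bounded from above the dimension of the endpoints of each network, and they left the other surfaces aside. Dauvergne~\cite{Dau} then found the $27$ networks of the directed landscape. He conjectured that they all occur in the Brownian sphere, together with one more, and he predicted their dimensions. For related results in Liouville quantum gravity, see~\cite{Gwy,BK,BGH}.

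A network on a general surface may wind around handles or end on the boundary, so a local comparison with the sphere is not enough. We rely on three facts.
\begin{enumerate}[($a$)]
\item Every geodesic meets a \emph{slice}, which is a piece of a Brownian sphere. It follows that its interior is made of geodesics between typical points.
\item Inside a slice, the metric can be multiplied by a bump function without changing null sets. The lengths of the edges of a network are therefore generic, and each cycle of the network costs one dimension.
\item Larger changes of the same kind force a prescribed planar network to appear.
\end{enumerate}
Cutting a network into two stars and a forest, and counting linear constraints, is Dauvergne's scheme~\cite{Dau}. Steering geodesics by bump functions goes back to Gwynne and Miller~\cite{GM}; see also~\cite{BK}. Differences of distance functions are used to locate stars in~\cite{BGH}, and slices come from~\cite{LG13,BM}.

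Throughout, $(X,d)$ is the Brownian surface of unit area and genus $g\ge0$, with $p\ge0$ boundary components of fixed positive lengths. Its area measure is $\mu$. Geodesics are nonconstant and have unit speed. We write $\dim$ for Hausdorff dimension and $\dimB$ for upper box dimension. Measurable means universally measurable.

\section{Main results}

\subsection{Number of geodesics}

\begin{thm}\label{thmnumber}
Almost surely, the following properties hold.
\begin{enumerate}[($i$)]
\item For every geodesic $\gamma:[0,T]\to X$ and all $0<s<t<T$, the path $\gamma|_{[s,t]}$ avoids $\partial X$ and is the only geodesic between its endpoints.
\item For all distinct $u,v\in X$, the number of geodesics from $u$ to $v$ is at most
\[ \big(3-\mathbf 1_{\{u\in\partial X\}}\big)\big(3-\mathbf 1_{\{v\in\partial X\}}\big). \]
\item The bound $9$ is attained. If $p\ge1$, the bounds $6$ and $4$ are attained as well.
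\end{enumerate}
\end{thm}

When $u$ is typical, the bound in~\cite{Bet} is the second factor alone. For the sphere, Theorem~\ref{thmnumber} is contained in~\cite{AKM,MQ}.

\subsection{Geodesic networks}

The \emph{network} of $(u,v)$ is the union of the geodesics from $u$ to $v$, seen as a directed graph. A \emph{pattern} is a finite directed graph with one source and one sink, whose other vertices have degree $3$, and which becomes a forest when the source and the sink are deleted. Here the edges are kept as open segments, so an edge from the source to the sink counts as a tree. We denote by $I$ and $J$ the degrees of the source and the sink, and by $k$ the number of trees. We set
\[ D(G)=11-2I-2J+k. \]

Up to isomorphism and reversal of all edges, there are $27$ planar patterns with $I,J\le3$~\cite{Dau}. There is exactly one nonplanar pattern with $I,J\le 3$, which we call $\mathsf K$. Its source is $u$, its sink is $v$, and its edges are
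\[ u\to a_1,\ \ u\to a_2,\ \ u\to c',\qquad a_1\to c,\ \ a_2\to c,\ \ c\to c',\qquad a_1\to v,\ \ a_2\to v,\ \ c'\to v. \]
This is an orientation of $K_{3,3}$ carrying five geodesics. To see that there is no other, note that if the vertices of each tree lie on a path, one can draw the source above these paths and the sink below. The only remaining tree has six leaves, grouped in three pairs around a central vertex. It gives a nonplanar graph only when each pair is joined to both the source and the sink.

Finally, let $\mathsf G_*$ be the pattern with $I=4$ and $J=k=3$. It consists of three disjoint strands, one of which starts with a double edge. We have $D(\mathsf K)=D(\mathsf G_*)=0$.

Let $\cN(G)$ be the set of pairs of distinct points of $X\setminus\partial X$ whose network is $G$.

\begin{thm}\label{thmnet}
\begin{enumerate}[($i$)]
\item Almost surely, the network of any two distinct interior points is, up to reversal, one of the $27$ planar patterns, $\mathsf K$ or $\mathsf G_*$. For each of these, $\dim\cN(G)\le D(G)$.
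\item Almost surely, for each of the $27$ planar patterns, $\cN(G)$ is nonempty and $\dim\cN(G)=D(G)$.
\item The set $\cN(\mathsf K)$ is empty if $g=0$. It is nonempty with positive probability if $g\ge1$.
\end{enumerate}
\end{thm}

To our knowledge, ($ii$) is new already for the sphere, where it was known for the networks of~\cite{AKM} and for a few others~\cite{MQ}. Assertion ($iii$) shows that the list of networks depends on the topology.

One would like to have the exact list, and we fall short of it by one graph: we do not decide whether $\mathsf G_*$ occurs. This is the additional network predicted in~\cite{Dau}. It is a critical case, like the existence of points emitting five disjoint geodesics~\cite{MQ}. Theorem~\ref{thmnet} proves the rest of the list and of the dimension formula conjectured there for the sphere.

\subsection{Geodesics in large quadrangulations}

Let $\mathfrak q_n$ be a uniform quadrangulation of genus $g$ with $n$ internal faces and $p$ holes, whose half-perimeters divided by $\sqrt{2n}$ converge to the boundary lengths of $X$. The distance between two paths is the largest distance between their positions at equal times, each path being stopped at its end.

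\begin{prop}\label{propdisc}
Let $\delta>0$ and $\eps_n\to0$. With probability tending to $1$, no two vertices $v,v'$ of $\mathfrak q_n$ are joined by ten paths of length at most $(1+\eps_n)\,d_{\mathfrak q_n}(v,v')$ lying at mutual distances at least $\delta n^{1/4}$.
\end{prop}

\subsection{Organization of the paper}

Section~\ref{secenc} recalls the results we use and explains how to perturb the metric. Section~\ref{secint} treats the interior of geodesics. We prove the upper bounds in Section~\ref{secup} and construct the planar networks in Section~\ref{seccons}. Section~\ref{secrem} contains the remaining proofs.

\section{Encoding and perturbing the surface}\label{secenc}

\subsection{Known results}

Given a point $\rho$ sampled from $\mu$, the surface is a quotient of a continuous map $\Mi$~\cite{Bet,BM}. This map consists of a \emph{floor}, which is a metric graph, and of real trees grafted on it. For the sphere it is a single tree. The contour of $\Mi$ is parametrized by $[0,1]$, read cyclically. The projection $\pi:[0,1]\to X$ sends Lebesgue measure to $\mu$. A continuous label function $\Lambda$ satisfies $d(\rho,\pi(s))=\Lambda(s)-\min\Lambda$; we regard it as a function on $\Mi$ and on $X$ as well. The \emph{simple geodesic} $\Phi_s$ joins $\pi(s)$ to $\rho$. At level $\ell\le\Lambda(s)$, it visits the image of the first time after $s$, or equivalently of the last time before $s$, at which $\Lambda=\ell$. We use the following facts.

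\begin{enumerate}[(E1)]
\item \cite{Bet,LG10} The geodesics to $\rho$ are the $\Phi_s$. Two distinct points of $\Mi$ are identified in $X$ only if they are leaves whose common label is the minimum of $\Lambda$ on a contour arc joining them. One-sided local minima of $\Lambda$ code leaves. A point has as many geodesics to $\rho$ as there are visits of the contour to a representative of it in $\Mi$: one for $\mu$-almost every point, at most three in general, and at most two on $\partial X$. An interior point of a geodesic to $\rho$ has only one, and is not on the floor. The image of the floor consists of $\partial X$ and of the points joined to $\rho$ by two nonhomotopic geodesics.

\item \cite{LG13,Mie,BM} Let $m$ be the minimum of $\Lambda$ on a contour arc joining $s$ and $t$. The path that goes down $\Phi_s$ to level $m$ and then up $\Phi_t$ has length $\Lambda(s)+\Lambda(t)-2m$. Call it a \emph{link}. Then $d$ is the infimum of the lengths of finite concatenations of links.

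\item \cite{Bet,BM} Outside the cases of the sphere and the disk, the floor is a trivalent map with one internal face and $p$ disjoint holes, and each such map has positive probability. Subject to the constraints on total area and boundary lengths, its edge lengths, forest masses and vertex labels have a positive density. Given these, the edges carry Brownian bridges of labels and Brownian forests. In all cases with a floor, the trees are independent Brownian snakes given their durations, their roots and the labeled floor.
\end{enumerate}

The next facts concern the sphere. They are due to Miller and Qian~\cite{MQ} and hold almost surely.
\begin{enumerate}[(S1)]
\item If geodesics $\gamma_n$ converge uniformly to a geodesic $\gamma:[0,T]\to X$, and $0<s<t<T$, then $\gamma([s,t])\subseteq\gamma_n$ for large $n$ (Theorem~1.1 there).
\item For any two geodesics $\gamma,\gamma'$, the set $\{t\in(0,T):\gamma(t)\in\gamma'\}$ is connected (Theorem~1.3).
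\item For $r>0$, the set of points emitting $I$ geodesics of length $r$, disjoint except at their start, is empty if $I\ge6$ and satisfies $\dimB\le5-I$ otherwise.
\end{enumerate}
Theorem~1.4 of~\cite{MQ} states (S3) for Hausdorff dimension. Its proof counts balls of a common radius, and gives the form above. See also the remark ending Section~\ref{secup}.

For a continuous function $f$, let $d_f$ be the length metric with length element $e^f\,ds$.
\begin{enumerate}
\item[(W)] \cite{MS,GM,AHS} The Brownian sphere with free area and three points sampled from $\mu$ can be identified with $(\widehat{\mathbb C},0,1,\infty)$, equipped with the $\sqrt{8/3}$-Liouville metric and measure of a field $h$. The $\sigma$-finite law of $h$ is equivalent to that of a Gaussian free field plus a deterministic function plus a constant sampled from Lebesgue measure. Adding a fixed multiple of $f$ to $h$ changes $(d,\mu)$ into $(d_f,e^{4f}\mu)$.
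\end{enumerate}
Let $\cF$ be the countable set of functions that are piecewise linear, with rational values at the vertices, on a dyadic subdivision of a fixed triangulation of $\widehat{\mathbb C}$. By the Cameron--Martin theorem, the law of $h$ is quasi-invariant under real multiples of elements of $\cF$. Hence an almost sure property of the sphere holds for all the $d_f$, $f\in\cF$. It also holds for $d_{tf}$, for almost every $t$.

We shall also use Eilenberg's inequality~\cite[2.10.25]{Fed} in the following form. If $F:Y\to\R^b$ is Lipschitz, then almost every fiber of $F$ is empty or has dimension at most $\dim Y-b$.

\subsection{Slices}

A \emph{subtree} $\tau$ is a tree of $\Mi$, or the part of a tree coded by an excursion of the contour above some height. Let $[l,r]$ be its coding interval. Its two \emph{sides} are the images of the times $s\in[l,r]$ such that $\Lambda(s)=\min_{[l,s]}\Lambda$, respectively $\Lambda(s)=\min_{[s,r]}\Lambda$. They are portions of $\Phi_l$ and $\Phi_r$. The \emph{open slice} $S(\tau)$ is the image of the other times of $[l,r]$.

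The snake $\tau$ also codes a Brownian sphere $M(\tau)$, oriented by the contour. Its root and its point of minimal label are two independent uniform points~\cite{LG10}. The two sides are glued in $M(\tau)$ into the geodesic between these points, which we call the \emph{slit}.

In the same way, a segment of the floor or of a branch, with the forests on its two flanks, is coded by two intervals. It has four sides, and we call the image of the remaining times an \emph{open quadrilateral}.

\begin{lem}\label{lemloc}
Open slices and open quadrilaterals are open sets, whose local metric depends only on their own coding. In particular, $S(\tau)$ is locally isometric to $M(\tau)$ minus the slit. The local metric outside $\pi([l,r])$ depends on $\tau$ only through $\min_\tau\Lambda$.
\end{lem}

\begin{proof}
The times defining such a piece form an open set, which by (E1) is saturated for $\pi$. So the piece is open. Consider a link starting from one of these times. If its arc leaves the coding interval, the link descends to a side. Thus a chain of links that starts in the piece and is shorter than the distance to the sides only involves the coding of the piece, and (E2) gives the first two claims. The length of a link that avoids $\pi([l,r])$ involves $\tau$ at most through its minimal label, which gives the last claim.
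\end{proof}

Let $(\rho_i)$ and $(x_i)$ be two sequences of points, all sampled independently from $\mu$. Let $\cO$ be the union of the open slices of the trees in the encodings based at the $\rho_i$. For the sphere, set $\cO=X$. Each point of $\cO$ has a neighborhood isometric to an open subset of a Brownian sphere.

\subsection{Perturbations}

\begin{prop}\label{proppert}
Let $A$ be a measurable set of compact metric spaces with $n$ marked points. Almost surely on the event $(X,d,x_1,\dots,x_n)\in A$, the following holds. Let $z\in\cO$, let $W$ be a neighborhood of $z$ and let $F$ be a closed nowhere dense set. Then there are continuous functions $\varphi,\psi\ge0$ supported in $W$, with $\varphi(z)>0$ and $F\cap\operatorname{supp}\psi=\varnothing$, and a continuous function $s(\cdot)$ with $s(0)=0$, such that $0$ is a Lebesgue density point of
\[ \{t:(X,d_{t\varphi+s(t)\psi},x_1,\dots,x_n)\in A\}. \]
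\end{prop}

\begin{proof}
\textbf{Step 1.} We first treat the sphere, allowing $A$ to depend on the orientation. Adding marks if necessary, we use (W). Fix nonzero $\varphi,\psi\ge0$ in $\cF$ with disjoint supports. Decompose $h$ into its coordinates $(t,s)$ along $\varphi,\psi$ and a remainder $h^\perp$. Given $h^\perp$, the law of $(t,s)$ is equivalent to Lebesgue measure. The area has the form $a_0+a_1(t)+a_2(s)$, where $a_1$ and $a_2$ are smooth with positive derivatives. So, given $h^\perp$ and the area, $s$ is a smooth function of $t$, and the law of $t$ is equivalent to Lebesgue measure on an interval. This holds for almost every area, hence for every area by scaling.

The area measures obtained for different values of $t$ are equivalent. Thus $t$ and the remaining marks have a joint law equivalent to a product. Fubini's theorem and the density theorem give the conclusion for this pair $(\varphi,\psi)$. There are countably many pairs, and one of them suits any given $z$, $W$, $F$.

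\textbf{Step 2.} In general, fix $i$ and a tree $\tau$ of the encoding based at $\rho_i$, say the $j$th longest. Condition on its duration, on the rest of the encoding, and on the contour times of the marks lying outside $\tau$. Write $X=X(\tau)$. By (E3), $M(\tau)$ is a Brownian sphere of given area with uniform marks.

Let $z\in S(\tau)$, and shrink $W$ so that its closure lies in $S(\tau)$. Apply Step~1 to the set of spheres $M(\tau')$ such that $X(\tau')\in A$, discarding the null set of $\tau'$ for which (E1) or (E2) fails. Put $f=t\varphi+s(t)\psi$. For $t$ in a set of density one at $0$, the sphere $(M(\tau),d_f)$ is isomorphic, with its marks and orientation, to some $M(\tau')$ with $X(\tau')\in A$. For small $t$ the slit is still the unique geodesic between its ends, and has the same length. So $\tau$ and $\tau'$ have the same minimal label.

The isomorphism preserves each bank of the slit. It therefore extends, by the identity outside the slice, to a homeomorphism from $(X(\tau),d_f)$ to $X(\tau')$. By Lemma~\ref{lemloc}, this homeomorphism preserves the lengths of paths in the open slice, outside the closed slice, and along the sides. The sides are geodesics in both spaces for small $t$. Any two points are thus joined by a geodesic meeting each side in a connected set, which is a finite concatenation of paths of these three kinds. Hence the homeomorphism is an isometry.
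\end{proof}

\section{Interior of geodesics}\label{secint}

\subsection{Extension to typical points}

By (S1) and Lemma~\ref{lemloc}, we have the following local confluence property.
\begin{enumerate}
\item[(C)] If geodesics $\gamma_n$ converge to $\gamma$, then any short enough segment of $\gamma$ around an interior point lying in $\cO$ is contained in $\gamma_n$ for large $n$.
\end{enumerate}
Take a countable dense family of geodesics, and let $\mathcal P$ be the set of points they visit at rational times. By (C), every geodesic contained in $\cO$ meets the countable set $\mathcal P$.

\begin{lem}\label{lemmeet}
Every geodesic meets $\cO$. Every point outside $\cO\cup\partial X$ is an interior point of a geodesic.
\end{lem}

\begin{proof}
There is nothing to prove for the sphere. Otherwise, let $\delta>0$ be such that loops of length at most $20\delta$ are contractible, and let $\rho=\rho_i$ be at distance more than $10\delta$ from $\partial X$. By (E1), the floor is at distance at least $10\delta$ from $\rho$. A point of $B(\rho,3\delta)\setminus\cO$ lies on a side of some tree. It therefore belongs to the union $T(\rho)$ of the initial parts of length $3\delta$ of the geodesics of length $10\delta$ from $\rho$. Since $\delta$ can be taken small and the $\rho_i$ are dense, the second assertion follows.

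The set $T(\rho)$ is a finite tree. Indeed, $\Lambda$ has finitely many excursions of height at least $7\delta$ above a given level, and geodesics from $\rho$ that have separated do not meet again before their ends.

Suppose that a geodesic $\gamma:[0,T]\to X$ avoids $\cO$. It is not contained in $\partial X$, because the Lipschitz function $\Lambda$ has infinite variation on every boundary arc. Shortening $\gamma$ and decreasing $\delta$, we may assume that $T\le\delta$ and $d(\gamma,\partial X)>11\delta$. If $y$ is one of the $\rho_i$ within distance $\delta$ of $\gamma$, then $\gamma$ is an injective path in the tree $T(y)$. Consequently,
\begin{equation}\label{eqV}
d(y,\gamma(t))=d(y,\gamma(c(y)))+|t-c(y)|,\qquad c(y)=\tfrac12\big(T+d(y,\gamma(0))-d(y,\gamma(T))\big).
\end{equation}
By continuity, \eqref{eqV} holds for every $y$ with $d(y,\gamma)<\delta$.

It follows from \eqref{eqV} and the triangle inequality that $c$ is constant along any geodesic from $y$ to $\gamma(c(y))$. If $y\in\cO$, such a geodesic meets $\mathcal P$. So $c$ takes countably many values on the part of $\cO$ within distance $\delta$ of $\gamma$. Now fix one $\rho_i$ near $\gamma$. As $T(\rho_i)$ is a finite tree in a surface, there is a small connected open set that avoids it and whose closure contains a nontrivial piece of $\gamma$. This set lies in $\cO$, so the continuous function $c$ is constant on its closure. This contradicts $c(\gamma(t))=t$.
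\end{proof}

\begin{prop}\label{propext}
Let $\gamma:[0,T]\to X$ be a geodesic and $0<s<T$. There are points $x_i$ arbitrarily close to $\gamma(s)$ such that $\gamma|_{[0,s]}$ is the beginning of a geodesic from $\gamma(0)$ to $x_i$.
\end{prop}

\begin{proof}
By Lemma~\ref{lemmeet}, there are $s<a<b<T$, as close to $s$ as we wish, and $\eps>0$, such that the $3\eps$-neighborhood of $\gamma([a,b])$ lies in $\cO$ and is isometric to a subset of a Brownian sphere. Call $t\in(a,b)$ \emph{bad} if some geodesic $\gamma_t$ from $\gamma(0)$ to $\gamma(t)$ avoids $\gamma((a,t))$. In this case, choose $w_t\in\mathcal P$ on $\gamma_t$, with $0<d(w_t,\gamma(t))<\eps$.

Suppose that $w_t=w_{t'}=w$ for two bad times $t<t'$. We can go from $w$ to $\gamma(t')$ along $\gamma_{t'}$, or along $\gamma_t$ and then $\gamma$. Only the second route visits $\gamma(t)$. Prolong both routes slightly, backward along $\gamma_t$ and forward along $\gamma$. We obtain two geodesics that contradict (S2). So the bad times are countable.

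Fix a time $t\in(a,b)$ that is not bad. For $y$ close enough to $\gamma(t)$, every geodesic from $\gamma(0)$ to $y$ meets $\gamma((a,t))$. Otherwise, we could extract a limit of geodesics avoiding $\gamma((a,t))$, and this limit would have an interior point in $\gamma((a,t))\subseteq\cO$, against (C). Take $y=x_i$, and replace the beginning of a geodesic from $\gamma(0)$ to $x_i$ by the corresponding part of $\gamma$.
\end{proof}

We write $[x_i,x_j]$ for the unique geodesic from $x_i$ to $x_j$.

\begin{corol}\label{corint}
Let $\gamma:[0,T]\to X$ be a geodesic and $0<s<t<T$.
\begin{enumerate}[($i$)]
\item The path $\gamma|_{[s,t]}$ lies in the interior of some $[x_i,x_j]$, with $x_i$ and $x_j$ arbitrarily close to its ends. It avoids $\partial X$ and is the only geodesic between its endpoints.
\item Property (S1) holds in $X$.
\item For small $r>0$, $\gamma|_{[0,r]}$ is the only geodesic between its endpoints.
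\item The points at which two geodesics merge or separate, away from their endpoints, form a countable set.
\end{enumerate}
\end{corol}

\begin{proof}
For ($i$), apply Proposition~\ref{propext} at both ends and use (E1). For ($ii$), apply (C) at a time before $s$ and a time after $t$, then use uniqueness. For ($iii$), Proposition~\ref{propext} and (E1) show that there are at most three geodesics from $\gamma(0)$ to $\gamma(t)$. By ($i$), each of those that differ from $\gamma$ first returns to $\gamma$ at a positive time. Any smaller $r$ works. Finally, a point as in ($iv$) is an end of the intersection of two of the $[x_i,x_j]$, and this intersection is a segment.
\end{proof}

This proves Theorem~\ref{thmnumber}~($i$). It also shows that two geodesics from $u$ to $v$ agree on a subinterval of $(0,d(u,v))$, possibly empty. A finite union of such geodesics is thus a finite directed graph, all of whose directed paths are geodesics. We call it a \emph{subnetwork} of $(u,v)$.

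\subsection{Branching points}

\begin{lem}\label{lemdeg}
In a subnetwork of $(u,v)$, every vertex other than $u$ and $v$ has degree $3$.
\end{lem}

\begin{proof}
Consider an encoding based at some $x_i$, and two disjoint subtrees $\tau,\tau'$ coded by excursions above rational heights. Given the unlabeled map, the difference between the labels of their roots has no atom, and it is independent of the label increments inside them. This yields the following property.
\begin{enumerate}
\item[($*$)] If $B(\tau)$ is a countable set of labels determined by $\tau$ and commuting with label shifts, then almost surely $\min_{\tau'}\Lambda\notin B(\tau)$.
\end{enumerate}
Local minima of $\Lambda$ code leaves, so they lie inside arbitrarily small subtrees of this kind. By ($*$), their values are distinct.

By symmetry, it suffices to consider a vertex $z$ with at least two incoming branches. Let $o$ be an outgoing branch. By Proposition~\ref{propext}, there is $\rho=x_i$ such that each incoming branch, followed by a portion of $o$, is part of a geodesic to $\rho$. Simple geodesics merge at local minima of $\Lambda$, whose values are distinct. Hence there are exactly two incoming branches $\iota_1,\iota_2$, and $z$ has three preimages $s_1<s_2<s_3$, with $\Lambda>\Lambda(z)$ on $(s_1,s_2)\cup(s_2,s_3)$.

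Take small disjoint subtrees $\tau_1,\tau_2,\tau_3$ around these times, so that $\Lambda(z)=\min_{\tau_2}\Lambda$. Near $z$, their sides are respectively $\iota_1\cup o$, the two branches $\iota_1$ and $\iota_2$, and $\iota_2\cup o$. The rest of a neighborhood of $z$ is covered by the three disjoint open slices. A second outgoing branch $o'$ must start in one of them.

It cannot start in $S(\tau_2)$. Indeed, points of this slice are reached from $z$ by geodesics starting back along $\iota_1$ or $\iota_2$, which would give a shortcut from $u$ to $o'$.

Suppose that it starts in $S(\tau_1)$; the case of $S(\tau_3)$ is identical. Near $z$, the geodesic formed by $\iota_1$ and $o'$ is also a geodesic of $M(\tau_1)$. To see this, note that a shortest competitor may be taken to follow the slit and then to stay in the open slice. Its second part is short, so in $X$ it starts from the side containing $z$. The competitor thus gives a path in $X$ with the same ends and length. Therefore $\Lambda(z)$ belongs to the set $B(\tau_1)$ of labels at which a geodesic of $M(\tau_1)$ separates from the slit. This set is countable by Corollary~\ref{corint}~($iv$), which contradicts ($*$).
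\end{proof}

\section{Upper bounds}\label{secup}

\subsection{Lengths are generic}

A \emph{gate} is the point at a rational fraction of some $[x_i,x_j]$. By Corollary~\ref{corint}, gates are dense along every geodesic, even if we require $[x_i,x_j]$ to be very short.

We shall often use the following observation. If all the geodesics between two points avoid a compact set, then these geodesics and their length are unchanged when $d$ is replaced by $d_f$, for $f$ uniformly small and supported in this set.

Fix gates $p_l,q_l$, for $1\le l\le m$, and a Lebesgue null set $N\subseteq\R^m$ depending measurably on $(X,d,x_1,\dots,x_n)$. Set $\lambda=(d(p_l,q_l))_{l\le m}$. We say that these data are \emph{free} if, for each $l$, the following holds. There is a unique geodesic from $p_l$ to $q_l$, and it has an interior point $z_l\in\cO$ with a neighborhood $W_l$ such that, for all small enough $f$ supported in $W_l$, replacing $d$ by $d_f$ changes neither the gates, nor $N$, nor the coordinates of $\lambda$ other than $\lambda_l$.

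\begin{lem}\label{lemgen}
Almost surely, if the data are free, then $\lambda\notin N$.
\end{lem}

\begin{proof}
Set $N_0=N$. Let $N_l$ be the set of points whose line in the $l$th coordinate direction meets $N_{l-1}$ in a set of positive length. By Fubini's theorem, $N_l$ is null. It is also invariant under translations in the first $l$ directions, so $N_m=\varnothing$. It thus suffices to rule out, for each $l$, the event $A=\{\lambda\in N_{l-1}\setminus N_l\}$ when the data are free.

Apply Proposition~\ref{proppert} to $A$, $z_l$, $W_l$, with $F$ the geodesic from $p_l$ to $q_l$. Let $\lambda_l(t)$ be the perturbed distance. For a set of $t$ with density one at $0$, it lies in a fixed null subset of $\R$, namely the section of $N_{l-1}$ through $\lambda$.

For small $t$, the perturbed geodesics from $p_l$ to $q_l$ are close to $F$. They avoid the support of $\psi$, and the integral of $\varphi$ along them is bounded below. Measuring the geodesic for $t'$ in the metric for $t<t'$, we get $\lambda_l(t')-\lambda_l(t)\ge c\,(t'-t)$ with $c>0$. So the preimage of a null set under $\lambda_l$ is null near $0$, a contradiction.
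\end{proof}

We shall apply this lemma to countably many choices of data at once.

\begin{lem}\label{lemforest}
Every subnetwork is a pattern.
\end{lem}

\begin{proof}
By Lemma~\ref{lemdeg}, we only have to exclude a simple undirected cycle avoiding $u$ and $v$. Split such a cycle into maximal directed arcs. The alternating sum of their lengths is zero. At each vertex where two arcs meet, prolong both along the third edge up to a gate. The alternating sum is unchanged, and each prolonged arc is the unique geodesic between its ends. The length of one of them is now a signed sum of the lengths of the others. The middle of one of its edges on the cycle lies on no other arc, and it contains a point of $\cO$. This contradicts Lemma~\ref{lemgen}, with $m=1$ and $N$ a singleton.
\end{proof}

\subsection{Endpoints}

An \emph{endpoint set} is a compact set of one of the following three kinds, where $r$ is rational:
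\begin{itemize}
\item the closure of the set of points of $B(x_i,r)$ emitting $I$ geodesics of length $r$, disjoint except at their start;
\item a geodesic $[x_i,x_j]$;
\item the intersection of $\partial X$ with the closed ball of radius $r$ around $x_i$.
\end{itemize}
Given gates $p_1,\dots,p_I$, let $\Delta(A)$ be the image of $A$ in $\R^I/\R(1,\dots,1)$ under $y\mapsto(d(y,p_i))_i$. Clearly $\dimB\Delta(A)\le\min(I-1,\dimB A)$.

\begin{lem}\label{lemend}
Let $u$ emit $I$ geodesics, disjoint except at $u$. In any neighborhood of $u$, we can choose a gate $p_i$ on each of them and an endpoint set $A\ni u$ such that $\dimB A\le\max(5-I,1)$ if $u\notin\partial X$, and $\dimB\Delta(A)\le1$ if $u\in\partial X$.
\end{lem}

\begin{proof}
If $u\in\cO$, take a set of the first kind and use (S3). If $u\notin\cO\cup\partial X$, then Lemma~\ref{lemmeet} and Corollary~\ref{corint} provide a set of the second kind.

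Let $u\in\partial X$. Choose the $p_i$ so that the geodesics from $u$ to them are unique. Take a closed topological disk bounded by an arc of $\partial X$ around $u$ and by a crosscut through $p_1,\dots,p_I$, numbered from left to right, such that these geodesics otherwise run in its interior. By Corollary~\ref{corint}, the geodesics to $p_i$ from points near $u$ stay in this disk. If $y,y'\in\partial X$ are near $u$ and $y$ is to the left of $y'$, then the geodesics from $y$ to $p_{i+1}$ and from $y'$ to $p_i$ meet. Exchanging their ends gives
\[ d(y,p_i)-d(y,p_{i+1})\le d(y',p_i)-d(y',p_{i+1}). \]
So all these differences are monotone along a boundary arc around $u$, and the image of this arc is a rectifiable curve. A small set of the third kind works.
\end{proof}

\subsection{Proof of the upper bounds}

Consider a subnetwork $G$ of $(u,v)$, with parameters $I,J,k$, and set $b=I+J-k-1$. On the $i$th edge at $u$, choose a point $z_i\in\cO$ and, after it, a gate $p_i'$. On the $j$th edge at $v$, choose a point $z_j'\in\cO$ and, before it, a gate $q_j'$. On an edge from $u$ to $v$, we take $p_i'$ before $q_j'$. Then use Lemma~\ref{lemend} to choose $A\ni u$ with gates $p_i$, and $A'\ni v$ with gates $q_j$, in balls much smaller than the distances from $u$ and $v$ to the $z_i$ and $z_j'$. For $(y,y')\in A\times A'$, set
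\[ w(y,y')=\big((d(y,p_i))_i,(d(q_j,y'))_j\big),\qquad \lambda=\big((d(p_i,p_i'))_i,(d(q_j',q_j))_j\big). \]

Say that $i$ and $j$ are \emph{linked} if a directed path of $G$ uses both edges. The bipartite graph of linked pairs has $k$ components. Hence the space $L$ of vectors $((a_i),(a_j'))$ such that $a_i+a_j'$ is the same for all linked pairs has dimension $k+1$. Let $P:\R^{I+J}\to\R^b$ be a linear surjection with kernel $L$. All directed paths of $G$ have the same length, so
\[ Pw(u,v)=\zeta-P\lambda, \]
where $\zeta$ depends only on the distances $d(p_i',q_j')$ of linked pairs.

Small perturbations near one of the points $z_i$, $z_j'$ change a single coordinate of $\lambda$. They do not change the gates, $\zeta$, $A$, $A'$ or the function $w$. Let $Z\subseteq\R^b$ be a null set determined by $A$, $A'$ and $w$. Lemma~\ref{lemgen}, applied to $N=\{\lambda:\zeta-P\lambda\in Z\}$, shows that
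\begin{equation}\label{eqZ}
Pw(u,v)\notin Z.
\end{equation}
There are countably many choices of pattern, gates and endpoint sets. So \eqref{eqZ} holds for all subnetworks simultaneously, for each of the two definitions of $Z$ below.

First let $Z=Pw(A\times A')$ if this set is null, and $Z=\varnothing$ otherwise. By \eqref{eqZ}, the set $Pw(A\times A')$ has positive measure. It is a linear image of $\Delta(A)\times\Delta(A')$. Moreover, the $I-k$ independent differences $a_i-a_{i'}$ between edges of a common tree vanish on $L$, so they factor through $P$; the same holds at the sink. With $\delta=\dimB\Delta(A)$ and $\delta'=\dimB\Delta(A')$, we obtain
\begin{equation}\label{eqcount}
I-k\le\delta,\qquad J-k\le\delta',\qquad I+J-k-1\le\delta+\delta'.
\end{equation}
By Lemma~\ref{lemend}, $\delta\le2$ in all cases, and $\delta\le1$ unless $u$ is an interior point and $I=3$. The same holds for $\delta'$.

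Suppose that $I\ge4$. Then $k\ge3$ and, since $J\ge k$, we have $3\le I-1\le b\le1+\delta'$. This forces $\delta'=2$, so that $v$ is an interior point, $J=k=3$ and $I=4$. Thus either $I,J\le3$, or $G$ is $\mathsf G_*$ or its reverse, which carry four geodesics.

Assume that $I,J\le3$, and let the $m$th tree have $I_m$ edges at $u$ and $J_m$ edges at $v$. The number of directed paths is at most $\sum_mI_mJ_m\le9$. If $u\in\partial X$, then $I\le k+1$, so every $I_m$ is at most $2$ and there are at most $2J\le6$ paths. If both points are on $\partial X$, then $I,J\le k+1$ and $b\le2$. This leaves at most four paths when $k=1$, and at most three when $k\in\{2,3\}$.

These bounds hold for every subnetwork. So the full network is itself a subnetwork, and we have proved Theorem~\ref{thmnumber}~($ii$) and the first part of Theorem~\ref{thmnet}~($i$).

Now let $u$ and $v$ be interior points. As $I,J\le4$, we have $\dim(A\times A')\le10-I-J$. Let $Z$ be the set of values whose fiber under $Pw$ is nonempty and has dimension larger than $\dim(A\times A')-b$. It is null by Eilenberg's inequality. By \eqref{eqZ}, $\cN(G)$ is covered by countably many fibers of dimension at most $10-I-J-b=D(G)$. This completes the proof of Theorem~\ref{thmnet}~($i$).\qed

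\begin{rem}
Theorem~\ref{thmnumber} only needs the Hausdorff form of (S3). Indeed, one factor with a box dimension bound is enough for the last inequality of \eqref{eqcount}, and such a factor is available unless $u,v\in\cO$ and $I,J\in\{4,5\}$. In that case, the first two inequalities leave at most seven paths. For the sphere, the dimension bound and the exclusion of $I,J\ge4$ also follow from~\cite[Theorem~1.5]{MQ}.
\end{rem}

\section{Construction of the planar networks}\label{seccons}

Until the end of the proof of Proposition~\ref{propcons}, we work on the Brownian sphere $M$, with a uniform point $\rho$.

\subsection{Level sets near a star}

\begin{lem}\label{lemcut}
A nontrivial continuum all of whose points have several geodesics to $\rho$ has dimension at least $2$.
\end{lem}

\begin{proof}
By (E1), its preimage in the tree $\Mi$ is a compact set of non-leaves, on which the projection is injective. This preimage is therefore a continuum, and it contains a segment of a branch. On this segment, the cactus bound~\cite{LG10} reads $d(a,a')\ge\Lambda(a)+\Lambda(a')-2\min_{[a,a']}\Lambda$. The right side is the metric of the real tree coded by a piece of Brownian path, which has dimension $2$.
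\end{proof}

Let $u_0$ have exactly $I\in\{1,2,3\}$ geodesics to $\rho$. We call \emph{arms} short initial parts of them, chosen so that they are disjoint except at $u_0$ and are the unique geodesics between their ends. Take an interior point $p_i$ on each arm, and set $F_i(y)=d(y,p_i)-d(u_0,p_i)$. For a neighborhood $U$ of $u_0$ and $\eta\in\R^I$, let
\[ U_\eta=\{y\in U: F_i(y)-\eta_i\text{ does not depend on }i\}. \]
If $I=1$, then $U_\eta=U$ has dimension $4$.

\begin{lem}\label{lemlevel}
If $I=3$, then $U_\eta\ne\varnothing$ for all small $\eta$. If $I=2$, then $U_\eta$ contains a nontrivial continuum for all small $\eta$, and $\dim U_\eta\ge2$ for almost all small $\eta$.
\end{lem}

\begin{proof}
By (S1), for $y$ near $u_0$, every geodesic from $y$ to $\rho$ passes through some $p_i$. The indices that occur are those minimizing $F_i(y)$. We may assume that $U$ is a small closed disk whose boundary meets each arm once.

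Let $I=3$, and let $y$ lie on the closed arc of $\partial U$ between arms $i$ and $j$. A geodesic from $y$ to $\rho$ through the third point $p_l$ stays near $u_0$ until it joins arm $l$. So it meets arm $i$ or arm $j$. By (E1), it cannot visit $u_0$, and once it meets one of these arms elsewhere it must follow it. Hence there is no such geodesic, and $F_l>\min(F_i,F_j)$ on this arc. These strict inequalities persist for the functions $F_i-\eta_i$ when $\eta$ is small. The Knaster--Kuratowski--Mazurkiewicz lemma gives a point of $U$ at which all three are minimal.

Let $I=2$. The function $F_1-F_2$ is negative on the first arm and positive on the second, away from $u_0$. Its level sets near $0$ thus separate $U$, so they contain nontrivial continua. Take $\varphi\ge0$ in $\cF$ supported near a point of the first arm beyond $p_1$, and positive at that point. For small $t$, replacing $d$ by $d_{t\varphi}$ changes $d(p_1,\rho)$ by an amount $\beta(t)$, and changes neither $d(p_2,\rho)$ nor the $F_i$ on $U$. As in Lemma~\ref{lemgen}, $\beta$ is bi-Lipschitz near $0$. For small $U$ and $t$, geodesics from $U$ to $\rho$ still pass through $p_1$ or $p_2$. So the points of $U$ where $F_1-F_2=-\beta(t)$ have two $d_{t\varphi}$-geodesics to $\rho$. Lemma~\ref{lemcut} applies to $d_{t\varphi}$ for almost every $t$, and the two metrics are bi-Lipschitz equivalent.
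\end{proof}

\subsection{Forcing a pattern}

\begin{prop}\label{propcons}
Let $G$ be a planar pattern with $I,J\le3$, and let $\sigma_*$ be the geodesic between two uniform points of $M$. With positive probability, the set of pairs $(u,v)\in\cN(G)$ such that $d(u,\sigma_*)>d(u,v)$ is nonempty and has dimension at least $D(G)$.
\end{prop}

\begin{proof}
\textbf{Step 1.} We draw $G$ in $M$. Choose distinct points $u_0$ and $v_0$ having $I$ and $J$ geodesics to $\rho$, and embed $G$ so that its edges at the source and the sink begin with arms of $u_0$ and $v_0$. We may take all the edges to be finite concatenations of geodesics. For this, put the other vertices at points with three arms, which are dense, approximate the rest of each edge by a piecewise geodesic path, and erase loops.

Select short segments $\sigma$, each of which is the unique geodesic between its ends: an initial part of each arm, and one segment strictly inside a geodesic piece of each edge not incident to $u_0$ or $v_0$. We call their midpoints \emph{checkpoints}. Those on the arms are denoted by $p_i$ and $q_j$.

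Choose heights $H$ on the vertices, with $H(u_0)=0$ and large positive increments along the edges. Choose a continuous $\varphi\ge0$, vanishing near the segments $\sigma$, such that the $e^\varphi$-length of each edge equals its increment. Extend $H$ along the edges accordingly. Let $K_0$ be the union of the segments $\sigma$ and of small closed balls around their ends, and let $K=G\cup K_0$. We take these balls so small that they are disjoint, that $\varphi$ vanishes near them, and that they meet $G$ only along the geodesic pieces through their centers. Then the shortest paths from $u_0$ to $v_0$ within $K$, for the $e^\varphi$-length, are exactly the directed paths of $G$.

\textbf{Step 2.} We raise the metric outside $K$. Let $f_n\in\cF$ be nonnegative, zero on $K_0$, and within $1/n$ of
\[ \varphi+\big(n^2d(\cdot,K)-n\big)^+ . \]
Write $d_n=d_{f_n}$. Paths of bounded $d_n$-length have subsequential limits, and these lie in $K$. By lower semicontinuity of length, $d_n$-geodesics whose ends tend to $u_0$ and $v_0$ converge, along subsequences, to directed paths of $G$. Likewise, the $d_n$-geodesics between two consecutive checkpoints converge to the arc of $G$ between them, and so do their lengths.

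Suppose that a sequence of $d_n$-geodesics converges to a path containing a segment $\sigma$. Take points $a_n,b_n$ on them tending to the ends of $\sigma$. By (S1), the $d$-geodesics from $a_n$ to $b_n$ lie in $K_0$ for large $n$. Since $f_n\ge0$, with equality on $K_0$, the $d$-geodesics and the $d_n$-geodesics between these points are the same. In particular, they contain the checkpoint of $\sigma$.

We deduce that there are neighborhoods $U$ of $u_0$ and $V$ of $v_0$ with the following properties, for all large $n$. Every $d_n$-geodesic from $U$ to $V$ passes through the checkpoints of some directed path of $G$. Moreover, $d_n$ and $d$ have the same distances and geodesics from $U$ to the $p_i$, and from the $q_j$ to $V$.

\textbf{Step 3.} We equalize the lengths. The pairs of consecutive checkpoints form a forest with $k$ components. So there are heights $H_n$ on the checkpoints, converging to $H$, whose increments are the $d_n$-distances between consecutive checkpoints. Let $m(i)$ and $m'(j)$ be the components of $p_i$ and $q_j$. For $\theta\in\R^k$ with $\theta_1=0$, set
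\[ \eta_i=H_n(p_i)-H(p_i)+\theta_{m(i)},\qquad \eta_j'=H(q_j)-H_n(q_j)-\theta_{m'(j)}. \]
Fix a large $n$ and let $\theta$ be small. If $(u,v)\in U_\eta\times V_{\eta'}$, then all directed paths of $G$ give routes of the same $d_n$-length from $u$ to $v$. Hence all of these routes are geodesics.

We claim that, for almost every small $\theta$, the set $U_\eta$ is nonempty and has dimension at least $6-2I$. This follows from Lemma~\ref{lemlevel}, except when $I=2$ and $k=1$, where $\eta$ cannot be varied. In this case, both source edges lead to a common sink edge $j$. The points $x\in V$ for which $j$ is the only minimizer of $H_n(q_j)+d(q_j,x)$ form a nonempty open set. Every point of $U_\eta$ has two $d_n$-geodesics to such an $x$. Taking $x$ typical and applying Lemma~\ref{lemcut} to $d_n$ proves the claim. The same holds for $V_{\eta'}$.

The parameter $\theta$ is a Lipschitz function of $u\in U_\eta$, and the dimension of a product is at least the sum of the dimensions. Let $Y$ be the union of the sets $U_\eta\times V_{\eta'}$ over all small $\theta$ outside any given null set. By Eilenberg's inequality, $Y$ is nonempty and
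\[ \dim Y\ge(k-1)+(6-2I)+(6-2J)=D(G). \]

\textbf{Step 4.} We identify the $d_n$-network $G'$ of a pair $(u,v)\in Y$. Sections~\ref{secint} and~\ref{secup} apply to $d_n$. Between the $p_i$ and the $q_j$, the graph $G'$ is a copy of the corresponding part of $G$. Indeed, geodesics between consecutive checkpoints are unique and close to their arcs, and the two that belong to a given vertex of $G$ merge or separate exactly once.

Suppose that the part of $G'$ before the $p_i$ connects some $p_i$ to another $p_{i'}$ without using $u$. If $m(i)=m(i')$, this contradicts Lemma~\ref{lemforest}. Otherwise, $d(u,p_i)-d(u,p_{i'})$ is a signed sum of distances between $p_i$, $p_{i'}$ and points of the countable set of Corollary~\ref{corint}~($iv$). This happens only for a null set of $\theta$, which we discard. We do the same at $v$.

Now $G'$ has $k$ trees. Either it equals $G$, or its source or its sink has a larger degree, in which case $D(G')\le D(G)-2$. By Theorem~\ref{thmnet}~($i$), the pairs of the second kind do not exist if $D(G)<2$, and they form a set of dimension at most $D(G)-2$ otherwise. So $Y$ contains a nonempty set of dimension at least $D(G)$ whose pairs have network $G$.

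\textbf{Step 5.} The $d_n$-distance from $U$ to a fixed point outside $K$ tends to infinity, while $d_n(u,v)$ stays bounded. Thus, for large $n$, there is an open ball such that the geodesic between any two of its points stays farther than $d_n(u,v)$ from $u$, for all $(u,v)\in Y$. We have shown that, for almost every $h$, some $d_f$ with $f\in\cF$ possesses such a set of pairs and such a ball. Since $\cF$ is countable, quasi-invariance shows that $d$ itself does so on a set of positive measure. This property is scale invariant, so it has positive probability at unit area. Finally, two uniform points fall in the ball with positive probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmnet}~($ii$)]
The encoding of $X$ contains infinitely many trees, which are independent given their durations. For the sphere, use the subtrees grafted on the branch from the root to a uniform leaf. The event of Proposition~\ref{propcons} is scale invariant. So it almost surely occurs for one of the spheres $M(\tau)$, with $\sigma_*$ the slit. For the pairs $(u,v)$ it provides, the paths from $u$ of length at most $d(u,v)$ stay in the open slice. By Lemma~\ref{lemloc}, these pairs have the same network in $X$, and the dimension of their set is preserved.
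\end{proof}

\section{Remaining proofs}\label{secrem}

\subsection{The nonplanar network}

\begin{proof}[Proof of Theorem~\ref{thmnet}~($iii$)]
If $g=0$, then $X$ embeds in the sphere and contains no copy of $K_{3,3}$. Let $g\ge1$. We find a suitable quadrilateral in the Brownian sphere, and then place it at a vertex of the floor of $X$.

\textbf{Step 1.} Let $u$ and $\rho$ be uniform points of the sphere, let $\sigma_*$ be the geodesic between them, and let $\Lambda=d(\rho,\cdot)$. We claim that, with positive probability, some point $v$ has exactly three geodesics to $u$, which leave $\sigma_*$ at a point $a_1$ on the left and at points $a_2,a_3$ on the right, with
\[ \Lambda(a_3)<\min\big(\Lambda(a_1),\Lambda(a_2)\big). \]

To see this, use the encoding based at $u$, in which $\rho$ is a uniform leaf. Follow a branch from this leaf, and let $v$ be the root of a subtree grafted on it. The three geodesics from $v$ to $u$ join $\sigma_*$ at three levels. These are the minimal label seen so far on the flank opposite to the subtree, and the minimal labels seen on its own flank just before and just after it. We need the second of these to be the largest, and all three to exceed the global minimum. This has positive probability, since the flanks carry Brownian forests. By reflection symmetry, we may name left and right as above.

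\textbf{Step 2.} Choose $j\in\sigma_*$ with $\Lambda(a_3)<\Lambda(j)<\min(\Lambda(a_1),\Lambda(a_2))$. Now use the encoding based at $\rho$, with the tree rooted at $u$. Let $x$ be a further uniform point, and let $w$ be the point at height $\xi$ on the branch from $u$ to $x$. Let $Q$ be the open quadrilateral along the segment from $u$ to $w$. We call its two coding intervals left and right, and we let $m$ be the minimal label on the left one. The two sides issued from $u$ will be called the \emph{near} sides.

Suppose that $x$ is close to $j$, on the left of $\sigma_*$, and that $w$ is close enough to $x$. By (S1), $m$ is close to $\Lambda(j)$, and the part of the frontier of $Q$ outside $\sigma_*$ is close to $j$, on the left. We claim that $Q$ then has the following property, with $\lambda=d(u,v)$.
\begin{enumerate}
\item[(P)] There are $v\in Q$ and $\lambda>0$ such that every path $\omega$ from the frontier of $Q$ to $v$, running in $Q$ after time $0$, satisfies
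\[ \Lambda(u)-\Lambda(\omega(0))+\operatorname{length}(\omega)\ge\lambda. \]
Equality holds for exactly three paths, disjoint except at $v$. They start at $a_1$ on the left near side and at $a_2,a_3$ on the right near side, and $\Lambda(a_3)<m<\min(\Lambda(a_1),\Lambda(a_2))$.
\end{enumerate}

If $\omega(0)\in\sigma_*$, then $\Lambda(u)-\Lambda(\omega(0))=d(u,\omega(0))$, and both the inequality and the equality cases follow from Step~1. For the other starting points, the inequality is strict. If not, letting $x\to j$, we would get paths that start on the left of $\sigma_*$, avoid $\sigma_*$, and converge to the geodesic from $j$ to $v$. This is impossible, because that geodesic follows $\sigma_*$ up to $a_3$ and then leaves it on the right.

Hence (P) has positive probability for some fixed rational $\xi$. By Lemma~\ref{lemloc}, it depends only on the coding of $Q$.

\textbf{Step 3.} We now work in $X$. Consider the one-face map of the torus with two vertices and three edges $e_1,e_2,e_3$ from the first to the second. Its contour is $e_1\bar e_2e_3\bar e_1e_2\bar e_3$. Attach the remaining handles and holes, if any, by a bridge to the middle of $e_2$. By (E3), the floor has this shape with positive probability. Let $u$ be the first vertex, visited at times $t_1<t_2<t_3$; it is an intertwined vertex in the sense of Chapuy~\cite{Cha}. The initial segment of length $\xi$ of $e_1$ defines a quadrilateral. Its left interval starts at $t_1$, and its right interval lies in $[t_2,t_3]$ and ends at $t_3$.

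Take as reference the law of a Brownian label path on $[0,\xi]$ flanked by two independent Brownian forests. In the unit sphere, the coding of $Q$ has a density with respect to this law, supported on total masses less than $1$. By (E3), the coding of our quadrilateral in $X$ has a density that is positive on all such masses. So it satisfies (P) with positive probability.

Given this quadrilateral and the unlabeled map, the other labels have full support, and the labels of $u$ and $w$ exceed $m$. Therefore, with positive probability, we also have
\[ \Lambda(a_3)<\min_{[t_1,t_2]}\Lambda<\min_{[t_3,1]\cup[0,t_1]}\Lambda<m. \]
On this event, $\Phi_{t_1}$ and $\Phi_{t_3}$ pass through $a_1$ and $a_2$ respectively, and then merge at a point $c$. They next merge with $\Phi_{t_2}$ at a point $c'$, before reaching $a_3$.

Cut any path from $u$ to $v$ at its last time outside $Q$. Since $\Lambda$ is $1$-Lipschitz, (P) shows that its length is at least $\lambda$. Equality holds exactly when it follows one of $\Phi_{t_1},\Phi_{t_2},\Phi_{t_3}$ to some $a_i$, and then the path given by (P). The network of $(u,v)$ is thus $\mathsf K$.
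\end{proof}

\subsection{Sharpness of the bounds}

\begin{proof}[Proof of Theorem~\ref{thmnumber}~($iii$)]
We adapt the construction of normal networks in~\cite{AKM}. Let $\alpha$ and $\alpha'$ be disjoint, each being a closed disk in the interior of $X$ or a closed arc of $\partial X$. Let $(y,y')\in\alpha\times\alpha'$. By Proposition~\ref{propext}, there are a gate $z\notin\alpha\cup\alpha'$ and indices $i,j$ such that $z$ lies on a geodesic from $y$ to $y'$, on one from $y$ to $x_i$, and on one from $y'$ to $x_j$. For fixed $(z,i,j)$, these are closed conditions on $(y,y')$. By Baire's theorem, one triple works on a product $\beta\times\beta'$ of nonempty relatively open sets.

Use the encoding based at $x_i$. If $\alpha$ is a disk, let $u\in\beta$ be the image of a branch point of a tree. If $\alpha$ is a boundary arc, let $u\in\beta$ be the root of a tree. Then $u$ has three, respectively two, geodesics $\Phi_s$ to $x_i$. Each of these times $s$ is a limit of times $s_n$ coding points of $\beta$ that have a unique geodesic to $x_i$. The $\Phi_{s_n}$ contain $z$ and converge to $\Phi_s$, so $\Phi_s$ contains $z$. As $z$ has a unique geodesic to $x_i$, we obtain three, respectively two, distinct geodesics from $u$ to $z$. Choose $v\in\beta'$ in the same way. Since $d(u,v)=d(u,z)+d(z,v)$, all the concatenations at $z$ are geodesics.
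\end{proof}

\subsection{Large quadrangulations}

\begin{proof}[Proof of Proposition~\ref{propdisc}]
By~\cite{BM} and Skorokhod's theorem, we may assume that the rescaled quadrangulations converge almost surely to $X$, inside a common compact metric space. Suppose that ten such paths exist for infinitely many $n$. By the Arzel\`a--Ascoli theorem, they converge along a subsequence to ten geodesics with common endpoints. Their mutual distances are positive, so they are distinct and their endpoints differ. This contradicts Theorem~\ref{thmnumber}~($ii$).
\end{proof}

\begin{thebibliography}{AKM17}
\bibitem[AKM17]{AKM} O.~Angel, B.~Kolesnik and G.~Miermont. Stability of geodesics in the Brownian map. \emph{Ann. Probab.} 45, 2017.
\bibitem[AHS17]{AHS} J.~Aru, Y.~Huang and X.~Sun. Two perspectives of the 2D unit area quantum sphere and their equivalence. \emph{Comm. Math. Phys.} 356, 2017.
\bibitem[Bet16]{Bet} J.~Bettinelli. Geodesics in Brownian surfaces (Brownian maps). \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 52, 2016.
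\bibitem[BM22]{BM} J.~Bettinelli and G.~Miermont. Compact Brownian surfaces II. Orientable surfaces. arXiv:2212.12511.
\bibitem[BGH26]{BGH} M.~Bhatia, E.~Gwynne and B.~Harper. Dimension lower bounds in random geometry via Lipschitz functions. arXiv:2606.10496.
\bibitem[BK25]{BK} M.~Bhatia and K.~Kavvadias. Strong confluence of geodesics in Liouville quantum gravity. arXiv:2512.09219.
\bibitem[Cha10]{Cha} G.~Chapuy. The structure of unicellular maps, and a connection between maps of positive genus and planar labelled trees. \emph{Probab. Theory Related Fields} 147, 2010.
\bibitem[Dau23]{Dau} D.~Dauvergne. The 27 geodesic networks in the directed landscape. arXiv:2302.07802.
\bibitem[Fed69]{Fed} H.~Federer. \emph{Geometric Measure Theory}. Springer, 1969.
\bibitem[Gwy21]{Gwy} E.~Gwynne. Geodesic networks in Liouville quantum gravity surfaces. \emph{Probab. Math. Phys.} 2, 2021.
\bibitem[GM21]{GM} E.~Gwynne and J.~Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223, 2021.
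\bibitem[LG10]{LG10} J.-F.~Le~Gall. Geodesics in large planar maps and in the Brownian map. \emph{Acta Math.} 205, 2010.
\bibitem[LG13]{LG13} J.-F.~Le~Gall. Uniqueness and universality of the Brownian map. \emph{Ann. Probab.} 41, 2013.
\bibitem[Mie13]{Mie} G.~Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. \emph{Acta Math.} 210, 2013.
\bibitem[MQ25]{MQ} J.~Miller and W.~Qian. Geodesics in the Brownian map: strong confluence and geometric structure. \emph{Mem. Amer. Math. Soc.}, no.~1602, 2025. arXiv:2008.02242.
\bibitem[MS21]{MS} J.~Miller and S.~Sheffield. Liouville quantum gravity and the Brownian map I, II, III. \emph{Invent. Math.} 219, 2020; \emph{Ann. Probab.} 49, 2021; \emph{Probab. Theory Related Fields} 179, 2021.
\end{thebibliography}

\end{document}
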